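\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\ML}{\mathrm{ML}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\GKdim}{GKdim}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Automorphism problem for skein algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the automorphism groups and the Morita equivalence classes of
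Kauffman bracket skein algebras of surfaces of complexity at least two, when
$q$ is not a root of unity and, for closed surfaces, whenever $q^8\neq 1$.
\end{abstract}

\maketitle

\section*{Introduction}

Let $\Sigma$ be a connected oriented surface of genus $g$ with $m$ punctures,
and let $q\in\C^\times$. The {\it skein algebra} $S_q(\Sigma)$ is spanned by the
framed links in $\Sigma\times[0,1]$ modulo the Kauffman relations: a crossing
equals $q$ times one smoothing plus $q^{-1}$ times the other, and a trivial loop
equals $-q^2-q^{-2}$. The product is given by stacking. The group $\Mod(\Sigma)$
of orientation-preserving mapping classes, which may permute the punctures, acts
on this algebra, and $H^1(\Sigma,\Z/2)$ acts by changing the signs of links. The
Automorphism Problem for skein algebras asks if

\medskip

{\it these two groups generate the whole group $\Aut S_q(\Sigma)$.}

\medskip

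Earlier results concern the commutative algebra $S_{-1}(\Sigma)$, which is the
coordinate ring of the $SL_2$-character variety \cite{Bu,PS}. \`El'-Huti studied
the cubic surfaces that arise from the smallest $\Sigma$ in 1974 \cite{El}.
March\'e-Simon proved in 2021 that, for closed $\Sigma$ of genus at least three,
the automorphisms of the character variety come from homeomorphisms and signs
\cite{MS}. This is the result closest to ours. It has no analogue for
$S_{-1}(\Sigma)$ when there are punctures, because that algebra depends only on
the free group $\pi_1(\Sigma)$. To our knowledge, the noncommutative problem has
been open for all surfaces whose {\it complexity} $n:=3g-3+m$ is at least two.

\begin{definition}
\label{def0.1}
The pair $(\Sigma,q)$ is called {\it admissible} if $n\geq 2$ and either
\begin{enumerate}
\item[(a)] $q$ is not a root of unity, or
\item[(b)] $\Sigma$ is closed and $q^8\neq 1$.
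\end{enumerate}
\end{definition}

Our main result solves the problem for admissible pairs. All isomorphisms and
equivalences in this paper are $\C$-linear.

\begin{theorem}
\label{thm0.2}
If $(\Sigma,q)$ is admissible, then the map
$$H^1(\Sigma,\Z/2)\rtimes\Mod(\Sigma)\longrightarrow \Aut S_q(\Sigma)$$
is surjective. It is bijective unless $\Sigma$ is closed of genus two, in which
case its kernel is generated by the hyperelliptic involution.
\end{theorem}

The reason is that the set of simple loops can be recovered, up to sign, from
the multiplication alone.

\begin{theorem}
\label{thm0.3}
Let $(\Sigma,q)$ and $(\Sigma',q')$ be admissible. For every isomorphism
$\phi:S_q(\Sigma)\to S_{q'}(\Sigma')$ there is a homeomorphism
$h:\Sigma\to\Sigma'$ such that $\phi(\gamma)=\pm h(\gamma)$ for all
noncontractible simple loops $\gamma$.
\end{theorem}

We also classify these algebras up to Morita and derived equivalence.

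\begin{theorem}
\label{thm0.4}
Let $(\Sigma,q)$ and $(\Sigma',q')$ be admissible. Put $e=2$ if $g\geq 1$ and
$e=4$ if $g=0$. The following are equivalent.
\begin{enumerate}
\item[(1)] $S_q(\Sigma)$ and $S_{q'}(\Sigma')$ are isomorphic.
\item[(2)] They are Morita equivalent.
\item[(3)] They are derived equivalent.
\item[(4)] $\Sigma$ is homeomorphic to $\Sigma'$ and $(q')^e=q^{\pm e}$.
\end{enumerate}
\end{theorem}

The method has a parallel in the work of Lu-Wu-Zhang on Morita cancellation
\cite[Section 2]{LWZ}, which extends the discriminant method of \cite{CPWZ}. They
sort the maximal ideals of the center according to whether the fiber of the
algebra has a Morita invariant property $\cP$. Every Morita equivalence respects
the resulting $\cP$-locus, and rigidity of the locus gives rigidity of the
algebra. A skein algebra can have center $\C$, so maximal ideals are not enough
here. We take the fibers at infinity instead, that is, at valuations. The
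$\cP$-locus then turns out to be a familiar rigid object.

\begin{theorem}[Theorem \ref{thm3.4}]
\label{thm0.5}
Suppose $n\geq 2$ and $q^8\neq 1$. The closure of the $\cP$-locus at infinity of
$S_q(\Sigma)$ {\rm(}Definition \ref{def2.1}{\rm)} is Thurston's space of measured
laminations on $\Sigma$.
\end{theorem}

Several ideas are borrowed. The relation between valuations and laminations
goes back to Morgan-Shalen \cite{MoS}. The route from valuations to the curve
complex, and the use of Abhyankar's inequality in Lemma \ref{lem2.3}, are due to
March\'e-Simon \cite{MS}. Valuations and leading terms have been used as
invariants of quantum and Poisson algebras in \cite{AD,Ar,HTWZ,Ya}. The main new
step is Theorem \ref{thm0.5}: noncommutativity forces every valuation in the locus
to satisfy Luo's equations for intersection numbers \cite{Lu2}.

Section 1 collects the facts on surfaces and skein algebras that we need. The
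locus at infinity is defined in Section 2 and computed in Section 3. Theorem
\ref{thm0.4} is proved in Section 4, and Theorems \ref{thm0.2} and \ref{thm0.3} in
Section 5. Section 6 discusses the cases that remain open.

\section{Definitions and Preliminaries}

We always assume $n\geq 2$. A {\it curve} is an isotopy class of simple loops that
are neither contractible nor peripheral. A {\it multicurve} is a possibly empty
union of disjoint curves, with parallel copies allowed. A pants decomposition
consists of $n$ curves. Geometric intersection number is denoted by $i$.

Let $\ML=\ML(\Sigma)$ be the space of compactly supported measured laminations. We
use the following results of Thurston; see \cite{FLP,PH}.
\begin{enumerate}
\item[(M1)] The numbers $i(\lambda,\gamma)$, for $\gamma$ a curve, embed $\ML$ as a
closed subset of a product of copies of $\R$. Finitely many curves already give a
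proper embedding.
\item[(M2)] Weighted curves are dense in $\ML$. The pairing $i$ is continuous and
symmetric on $\ML$, and $i(\lambda,\lambda)=0$.
\item[(M3)] In the $2n$ Dehn-Thurston coordinates, each $i(-,\gamma)$ is rational
piecewise linear, and the rational points are weighted multicurves.
\item[(M4)] If $\tau_\gamma$ is the Dehn twist along $\gamma$, then
$\tau_\gamma^N(\mu)/N\to i(\gamma,\mu)\gamma$ for each multicurve $\mu$.
\end{enumerate}
By (M1) and (M3), the numbers $i(\lambda,\gamma)$ have the same $\Q$-span as the
coordinates of $\lambda$. We call $\lambda$ {\it generic} if this span has
dimension $2n$. Generic laminations are dense.

Write $S=S_q(\Sigma)$. The peripheral loops $p_1,\dots,p_m$ are central, and the
multicurves form a basis of $S$ over the polynomial ring $\C[p_1,\dots,p_m]$
\cite{PS}. A multicurve is the product of its components. Put
$$K=\C(p_1,\dots,p_m),\qquad S_K=S\otimes_{\C[p_1,\dots,p_m]}K.$$
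For $f\in S_K$, let $\supp f$ be the set of multicurves occurring in $f$. For
$\lambda\in\ML$ define
$$v_\lambda(f)=\max\{i(\lambda,\mu)\mid \mu\in\supp f\},\qquad v_\lambda(0)=-\infty.$$
The same notation is used after extending the field $K$.

\begin{lemma}
\cite{PS,FKL1,FKL2,BKL}
\label{lem1.1}
Let $q\in\C^\times$ be arbitrary.
\begin{enumerate}
\item[(1)] $S$ is an affine noetherian domain of finite GK-dimension. It is a
finite module over its center if $q$ is a root of unity.
\item[(2)] For every field $F\supseteq K$, the $F$-algebra $S_K\otimes_KF$ has
GK-dimension $2n$. There is a pants decomposition $P$ such that
$v_P(ff')=v_P(f)+v_P(f')$ on this algebra.
\end{enumerate}
\end{lemma}

Part (2) is contained in the formula for the leading term of a product in
Dehn-Thurston coordinates; see \cite{FKL2,BKL}.

\begin{definition}
\label{def1.2}
A {\it block} is an incompressible one-holed torus or four-holed sphere
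$U\subset\Sigma$. Put $k=1$ in the first case and $k=2$ in the second, and put
$Q=q^k$. Two curves in $U$ are {\it neighbors} if they meet $k$ times.
\end{definition}

Deleting a curve $\alpha$ from a pants decomposition $P$ produces a block, called
the {\it block of $\alpha$}. Every block arises in this way, and $\alpha$ can be any
of its curves that is not parallel to its boundary. The boundary components of a
block are curves or peripheral loops, and two of them may be isotopic. At least one
is a curve, since $n\geq 2$.

For a torus with boundary $b$, put $c_\gamma=0$ and $w=b-q^2-q^{-2}$. For a sphere
with boundary $b_1,\dots,b_4$, put
$$c_\gamma=b_1b_2+b_3b_4,\qquad
w=b_1^2+b_2^2+b_3^2+b_4^2+b_1b_2b_3b_4-(q^2+q^{-2})^2,$$
where the numbering is such that $\gamma$ separates $b_1,b_2$ from $b_3,b_4$.
Neighbors $\alpha,\beta$ have exactly two common neighbors $\gamma,\bar\gamma$, and
$c_\gamma=c_{\bar\gamma}$. By \cite{BP} they can be labeled so that
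\begin{gather}
\label{E1.2.1}\tag{E1.2.1}
\alpha\beta=Q\gamma+Q^{-1}\bar\gamma+c_\gamma,\qquad
\beta\alpha=Q^{-1}\gamma+Q\bar\gamma+c_\gamma,\\
\label{E1.2.2}\tag{E1.2.2}
\bar\gamma\gamma=Q^2\alpha^2+Q^{-2}\beta^2+Qc_\alpha\alpha+Q^{-1}c_\beta\beta+w.
\end{gather}
The neighbors of $\alpha$ form a sequence $(\beta_t)_{t\in\Z}$ such that
$(\gamma,\bar\gamma)=(\beta_{t+1},\beta_{t-1})$ when $\beta=\beta_t$. The twist
$\tau_\alpha$ shifts this sequence by $\pm k$.

\begin{lemma}
\label{lem1.3}
Let $\mu$ be a weighted multicurve and let $\nu\in\ML$. If $i(\nu,\gamma)=0$ for all
curves $\gamma$ with $i(\mu,\gamma)=0$, then $\nu$ is supported on $\mu$. If
$i(\nu,-)\leq i(\mu,-)$, then moreover the weights of $\nu$ are at most those of
$\mu$.
\end{lemma}

\begin{proof}
Extend the support of $\mu$ to a pants decomposition $\{\alpha_j\}$. As $\nu$ misses
every $\alpha_j$, it is a combination of the $\alpha_j$. The weight of $\alpha_j$ is
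detected by a neighbor of $\alpha_j$ in its block.
\end{proof}

Let $\ell$ be a nonnegative function on curves, extended by zero to peripheral
loops. In a torus block put $C_\gamma=-\infty$ and $W=\ell(b)$. In a sphere block put
$$C_\gamma=\max\{\ell(b_1)+\ell(b_2),\ \ell(b_3)+\ell(b_4)\},\qquad
W=\max\Big\{2\max_j\ell(b_j),\ \sum_j\ell(b_j)\Big\}.$$
In both cases put $M_\gamma=\ell(\gamma)+\max\{\ell(\gamma),C_\gamma\}$.

\begin{theorem}[Luo \cite{Lu2}]
\label{thm1.4}
The function $\ell$ equals $i(\lambda,-)$ for some $\lambda\in\ML$ if and only if
\begin{align}
\label{E1.4.1}\tag{E1.4.1}
\ell(\alpha)+\ell(\beta)+\ell(\gamma)&=\max\{M_\alpha,M_\beta,M_\gamma,W\},\\
\label{E1.4.2}\tag{E1.4.2}
\ell(\gamma)+\ell(\bar\gamma)&=\max\{M_\alpha,M_\beta,W\}
\end{align}
whenever $\alpha,\beta$ are neighbors in a block and $\gamma,\bar\gamma$ are their
two common neighbors.
\end{theorem}

\begin{theorem}[Ivanov, Korkmaz, Luo \cite{Iv,Ko,Lu1}]
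\label{thm1.5}
Consider a permutation of the curves of $\Sigma$ that preserves disjointness in both
directions. If $(g,m)=(1,2)$, assume also that it preserves the set of separating
curves. Then it is induced by a homeomorphism.
\end{theorem}

Next we describe multiplication by a curve. For $j\geq 1$ put
$$s_j=q^{2j}+q^{-2j},\qquad F_j(x,y)=x^2+y^2-s_jxy+s_j^2-4.$$

\begin{lemma}
\label{lem1.6}
Let $L$ and $R$ be left and right multiplication by a curve $\alpha$ on $S_K$. Let
$0\neq f\in S_K$ and $r=v_\alpha(f)$.
\begin{enumerate}
\item[(1)] If $H\in K[x,y]$ and $H(L,R)f=0$, then
$$H(q^rT+q^{-r}T^{-1},\ q^{-r}T+q^rT^{-1})=0\quad\text{in } K[T^{\pm1}].$$
\item[(2)] $(L-R)\prod_{j=1}^rF_j(L,R)$ kills $f$. If $g=0$, the factors with $j$ odd
can be omitted.
\item[(3)] Suppose $\alpha$ belongs to a pants decomposition $P$, and let
$k\in\{1,2\}$ be the number attached to its block. There is $d\in S_K$ with
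$v_\alpha(d)=k$ and $F_k(L,R)d=0$ that commutes with the other curves of $P$. If
$k=1$, any neighbor of $\alpha$ will do.
\end{enumerate}
\end{lemma}

\begin{proof}
Filter $S_K$ by $v_\alpha$, and let $G_j$ be the $j$th quotient. On $G_0$, which is a
free $K[\alpha]$-module, we have $L=R$. Suppose a multicurve $\mu$ meets $\alpha$ in
$j>0$ points. All but two of the $2^j$ smoothings of $\alpha\mu$ contain an arc that
turns back, so they vanish in $G_j$. Therefore
\begin{equation}
\label{E1.6.1}\tag{E1.6.1}
L=q^jT+q^{-j}T^{-1},\qquad R=q^{-j}T+q^jT^{-1}\qquad\text{on } G_j,
\end{equation}
where $T$ twists by $1/j$ of a turn along $\alpha$. Since $T^j$ is a Dehn twist,
$G_j$ is a free $K[T^{\pm1}]$-module. This proves (1). Direct substitution shows that
\eqref{E1.6.1} implies $F_j(L,R)=0$. This proves (2), as $G_j=0$ for odd $j$ when
$g=0$.

For (3), put $d_t=\beta_t$ if $k=1$ and $d_t=\beta_{t+2}-\beta_t$ if $k=2$. By
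\eqref{E1.2.1}, the formulas \eqref{E1.6.1} hold exactly on the span of the $d_t$,
with $j=k$ and $Td_t=d_{t+1}$. Any $d_t$ serves as $d$.
\end{proof}

\section{Morita invariance and the $\cP$-locus at infinity}

Let $A$ be a noetherian domain with quotient division ring $D$, and let $K$ be a
central subfield of $D$. We write valuations as degree functions. Thus a
{\it valuation} is a homomorphism $v:D^\times\to\R$ that vanishes on $K^\times$ and
satisfies $v(f+f')\leq\max\{v(f),v(f')\}$, where $v(0)=-\infty$. Equality holds if
$v(f)\neq v(f')$. The next definition is analogous to \cite[Definition 2.3]{LWZ}.

\begin{definition}
\label{def2.1}
The {\it fiber} of $A$ at $v$ is the division $K$-algebra
$$D(v)=\{f\mid v(f)\leq 0\}/\{f\mid v(f)<0\}.$$
For a property $\cP$ of $K$-algebras, the {\it $\cP$-locus at infinity} is
$$L^\infty_{\cP}(A)=\{v\mid D(v)\text{ has property }\cP\}.$$
Closures are taken for pointwise convergence on $D^\times$. {\bf From now on $\cP$ is
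the property of being Morita equivalent to $K$.} For a fiber this means $D(v)=K$.
\end{definition}

Let $v\in L^\infty_{\cP}(A)$. Two elements of the same value are proportional over $K$
up to a term of lower value. Hence there are scalars
$\langle f,f'\rangle\in K^\times$ with
$$ff'=\langle f,f'\rangle f'f+(\text{a term of lower value}).$$
This pairing is bimultiplicative on $D^\times$ and depends only on $v(f)$ and $v(f')$.

The following lemma plays the role of \cite[Lemma 2.5]{LWZ}.

\begin{lemma}
\label{lem2.2}
Let $A$ and $A'$ be affine noetherian domains of finite GK-dimension that are Morita
equivalent, or just derived equivalent. Then their quotient division rings can be
identified in such a way that
\begin{equation}
\label{E2.2.1}\tag{E2.2.1}
aAb\subseteq A',\qquad a'A'b'\subseteq A
\end{equation}
for some nonzero $a,b,a',b'$. If this identification matches the chosen central
subfields, then $L^\infty_{\cP}(A)=L^\infty_{\cP}(A')$.
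\end{lemma}

\begin{proof}
By \cite{Ri} there are mutually inverse bounded complexes of bimodules $X$ and $Y$,
over $(A,A')$ and $(A',A)$ respectively, whose cohomology is finitely generated on
each side. A bimodule $M$ that is finitely generated on each side has the same
GK-dimension on both sides, and it is a torsion $A$-module if and only if
$\GKdim M<\GKdim A$ \cite[Chapter 5]{KL}. Since $X$ is invertible, its cohomology is
torsion on neither side. So $\GKdim A=\GKdim A'$.

It follows that the left and right torsion submodules of any such $M$ coincide. A
nonzero element of $A'$ then acts injectively, hence bijectively, on the finite
dimensional $D$-space $D\otimes_AM$. By symmetry,
$$D\otimes_AM=D\otimes_AM\otimes_{A'}D'=M\otimes_{A'}D'.$$
Thus $X$ and $Y$ localize to inverse complexes of bimodules over $D$ and $D'$.
Dimensions multiply under tensor product, so the localized cohomology of $X$ is one
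dimensional on each side. A generator identifies $D$ with $D'$, and the image of
$H^*(X)$ becomes a nonzero $(A,A')$-bimodule $M\subseteq D$, finitely generated on
each side. Take $b=a'$ nonzero in $M$, and choose $a,b'$ with $aM\subseteq A'$ and
$Mb'\subseteq A$. The last assertion holds because the locus depends only on $D$ and
$K$.
\end{proof}

We now take $A=S$ and $K=\C(p_1,\dots,p_m)$.

\begin{lemma}
\label{lem2.3}
Let $\lambda\in\ML$.
\begin{enumerate}
\item[(1)] $v_\lambda$ extends to a valuation of $D$, which depends continuously on
$\lambda$.
\item[(2)] If $\lambda$ is generic, then $i(\lambda,-)$ is injective on multicurves
and $v_\lambda\in L^\infty_{\cP}(S)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For fixed $f\in S_K$ the number $v_\lambda(f)$ is continuous in $\lambda$. So the
$\lambda$ for which $v_\lambda(ff')=v_\lambda(f)+v_\lambda(f')$ holds identically form
a closed $\Mod(\Sigma)$-stable cone. This cone contains a pants decomposition by Lemma
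\ref{lem1.1}(2). It then contains every curve by (M4), and it is all of $\ML$ by (M2).
A valuation of an Ore domain extends to the quotient division ring.

(2) The proof of (1) also applies with $q=-1$ over an algebraic closure $\bar K$. There
$v_\lambda$ is a valuation of rational rank $2n$ on a field of transcendence degree
$2n$ over $\bar K$. By Abhyankar's inequality its residue field is $\bar K$. If
distinct multicurves $\mu,\nu$ had the same value, some $\mu-c\nu$ would have a smaller
value, contrary to the definition of $v_\lambda$. This proves injectivity, a statement
that does not involve $q$. For any $q$, each nonzero element of $S_K$ now has a single
leading multicurve, determined by its value. Hence $D(v_\lambda)=K$.
\end{proof}

\section{Proof of Theorem \ref{thm0.5}}

{\bf In this section $q^8\neq 1$.} We fix $v\in L^\infty_{\cP}(S)$ and write $\ell$ for
its restriction to curves.

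\begin{lemma}
\label{lem3.1}
$\ell(\alpha)>0$ for every curve $\alpha$.
\end{lemma}

\begin{proof}
Suppose not. Then $v(\alpha-c)<0$ for some $c\in K$. Take $d$ and $k$ as in Lemma
\ref{lem1.6}(3), and put $s=s_k$. Note that $s\neq\pm2$. The elements
$x=d\alpha d^{-1}$ and $y=d^{-1}\alpha d$ also have residue $c$. The relation
$F_k(L,R)d=0$ gives
\begin{equation}
\label{E3.1.1}\tag{E3.1.1}
\alpha^2+x^2-s\alpha x=4-s^2=\alpha^2+y^2-sy\alpha.
\end{equation}
Taking residues, we see that $(2-s)c\neq 0$.

Commute the first equation with $\alpha$. For $z=[\alpha,x]$ this yields
$xz+zx-s\alpha z=0$. If $z\neq 0$, the left side is $(2-s)cz$ plus terms of lower
value, which is impossible. So $[\alpha,x]=0$, and likewise $[\alpha,y]=0$. Now
\eqref{E3.1.1} gives $xz+zy-s\alpha z=0$ for $z=x-y$, and the same reasoning shows
$x=y$.

Thus $(L-R)d^2=0$. We have $v_\alpha(d^2)=2k$ by Lemma \ref{lem2.3}(1). Lemma
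\ref{lem1.6}(1) now gives $q^{4k}=1$, a contradiction.
\end{proof}

\begin{lemma}
\label{lem3.2}
Let $\alpha$ be a curve.
\begin{enumerate}
\item[(1)] For all $f\in D^\times$, the scalar $\langle\alpha,f\rangle$ is a power of
$q^2$. It is a power of $q^4$ if $g=0$.
\item[(2)] For $d$ as in Lemma \ref{lem1.6}(3), $\langle\alpha,d\rangle=q^{\pm2k}$.
\item[(3)] The values of $\ell$ on the curves of a pants decomposition are linearly
independent over $\Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose $H(L,R)f=0$ with $f\neq0$, and let $H_0$ be the top homogeneous part of $H$.
Since $v(\alpha)>0$, the terms of highest value give
$H_0(\langle\alpha,f\rangle,1)=0$. The top part of $F_j$ is
$(x-q^{2j}y)(x-q^{-2j}y)$. So (1) and (2) follow from Lemma \ref{lem1.6}(2,3).

(3) Suppose $\sum a_j\ell(\alpha_j)=0$ with coprime integers $a_j$. Then
$\prod\alpha_j^{a_j}$ pairs trivially with every element. Pairing it with the element
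$d$ attached to $\alpha_j$ gives $q^{4a_j}=1$ for each $j$. Hence $q^4=1$, a
contradiction.
\end{proof}

\begin{proposition}
\label{pro3.3}
There is $\lambda\in\ML$ with $\ell=i(\lambda,-)$.
\end{proposition}

\begin{proof}
We check the equations of Theorem \ref{thm1.4} in a given block. By Lemma
\ref{lem3.2}(3), distinct monomials in its boundary curves have distinct values. When
$c_\gamma$ and $w$ are expanded in these monomials, the coefficients are sums of
monomials in the $p_j$, so none of them cancels. The only exception is the constant
term of $w$, which does not matter because $W>0$. Hence
$$v(c_\gamma)=C_\gamma,\qquad v(w)=W.$$
Lemma \ref{lem3.2}(3) also shows that $\ell(\gamma)\neq C_\gamma$. By \eqref{E1.2.1},
$$Q\alpha\beta-Q^{-1}\beta\alpha=(Q^2-Q^{-2})\gamma+(Q-Q^{-1})c_\gamma,$$
and both coefficients on the right are nonzero. Therefore
$\max\{\ell(\gamma),C_\gamma\}\leq\ell(\alpha)+\ell(\beta)$. The same holds for
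$\bar\gamma$. Together with \eqref{E1.2.1} this gives
\begin{equation}
\label{E3.3.1}\tag{E3.3.1}
\ell(\alpha)+\ell(\beta)=\max\{\ell(\gamma),\ell(\bar\gamma),C_\gamma\}
\end{equation}
for every pair of neighbors.

Put $\sigma=\ell(\alpha)+\ell(\beta)+\ell(\gamma)$. Applying \eqref{E3.3.1} to the three
pairs among $\alpha,\beta,\gamma$, we get $M_\alpha,M_\beta,M_\gamma\leq\sigma$. By
\eqref{E1.2.1} and \eqref{E1.2.2},
$$Q\alpha\beta\gamma=Q^2\alpha^2+Qc_\alpha\alpha+Q^{-2}\beta^2+Q^{-1}c_\beta\beta
+Q^2\gamma^2+Qc_\gamma\gamma+w.$$
Solving for $w$ shows that $W\leq\sigma$. The identity also shows that
$\sigma\leq\max\{M_\alpha,M_\beta,M_\gamma,W\}$. This proves \eqref{E1.4.1}, and
exchanging $\alpha$ and $\beta$ proves it for $\bar\gamma$.

Put $N=\max\{M_\alpha,M_\beta,W\}$. This is the largest value of the five terms on the
right of \eqref{E1.2.2}, so $\ell(\gamma)+\ell(\bar\gamma)\leq N$. If the maximum in
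\eqref{E3.3.1} is $\ell(\bar\gamma)$, then
$\ell(\gamma)+\ell(\bar\gamma)=\sigma\geq N$. The case where it is $\ell(\gamma)$ is
symmetric. In the remaining case the block is a sphere and
$\ell(\beta)=C_\gamma-\ell(\alpha)$. Modulo the $\Q$-span of the $\ell(b_j)$, the values
of the five terms are then
$$2\ell(\alpha),\quad -2\ell(\alpha),\quad \ell(\alpha),\quad -\ell(\alpha),\quad 0.$$
They are distinct by Lemma \ref{lem3.2}(3), so $v(\bar\gamma\gamma)=N$. This proves
\eqref{E1.4.2}.
\end{proof}

\begin{theorem}
\label{thm3.4}
$L^\infty_{\cP}(S)=\{v_\lambda\mid\lambda\text{ is generic}\}$, and
$\lambda\mapsto v_\lambda$ is a homeomorphism from $\ML$ onto the closure of this set.
\end{theorem}

\begin{proof}
Let $\lambda$ be as in Proposition \ref{pro3.3}. We show that it is generic. Fix a pants
decomposition $\{\alpha_j\}$, and let $k_j\in\{1,2\}$ be the number attached to the block
of $\alpha_j$. By (M4) and Lemma \ref{lem3.1}, the neighbors $\beta_t$ of $\alpha_j$
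satisfy $\ell(\beta_t)\to\infty$. So for some $t$ the term $\beta_{t+1}$ has strictly the
largest value on the right sides of \eqref{E1.2.1}. Put $\eta_j=\beta_t$. Then
$$\langle\alpha_j,\eta_j\rangle=q^{2k_j},\qquad
\langle\alpha_r,\eta_j\rangle=1\quad(r\neq j).$$
Let $u=\prod\alpha_j^{a_j}\prod\eta_j^{e_j}$. We claim that
\begin{equation}
\label{E3.4.1}\tag{E3.4.1}
\langle u,-\rangle=1\quad\Longrightarrow\quad q^{8a_j}=q^{8e_j}=1\ \text{ for all } j.
\end{equation}
Pairing $u$ with $\alpha_j$ gives $q^{4e_j}=1$. By Lemma \ref{lem3.2}(1),
$\langle\eta_j,\eta_r\rangle^{e_j}=\pm1$ for all $j,r$. Pairing $u$ with $\eta_r$ now
gives $q^{2k_ra_r}=\pm1$, and the claim follows.

If the $2n$ numbers $\ell(\alpha_j),\ell(\eta_j)$ satisfied a relation with coprime
integer coefficients, \eqref{E3.4.1} would give $q^8=1$. Hence $\lambda$ is generic. By
Lemma \ref{lem2.3}(2), the values $v(\mu)=i(\lambda,\mu)$ of distinct multicurves are
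distinct, so $v=v_\lambda$. The other inclusion is Lemma \ref{lem2.3}(2). The last
assertion follows from (M1), Lemma \ref{lem2.3}(1) and the density of generic
laminations.
\end{proof}

\begin{corollary}
\label{cor3.5}
Let $(\Sigma,q)$ and $(\Sigma',q')$ be admissible. Any isomorphism $D\to D'$ of the
quotient division rings of their skein algebras maps $K$ onto $K'$. If there is one, then
$\Sigma$ is homeomorphic to $\Sigma'$, and $q$ is a root of unity if and only if $q'$ is.
\end{corollary}

\begin{proof}
Suppose $q$ is not a root of unity, and let $z\neq0$ be central in $D$. Some positive
multiple of $v(z)$ is the value of an element $u$ as in \eqref{E3.4.1}. Then
$\langle u,-\rangle=1$, so $u=1$ and $v(z)=0$. For some $c\in K$ the central element
$z-c$ has negative value, so it is zero. Thus the center of $D$ is $K$, and $D$ is
infinite dimensional over it. By Lemma \ref{lem1.1}(1), $q'$ is not a root of unity
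either, and $K$ maps onto $K'$. If both $q$ and $q'$ are roots of unity, then $K=K'=\C$.

Finally, $m$ is the transcendence degree of $K$, and $2n$ is the rational rank of the
valuations in $L^\infty_{\cP}(S)$. These two numbers determine $\Sigma$.
\end{proof}

\section{Proof of Theorem \ref{thm0.4}}

Let $(\Sigma,q)$ and $(\Sigma',q')$ be admissible, and use primes for the objects attached
to the second pair. Suppose that $D=D'$ and that $S,S'$ satisfy \eqref{E2.2.1}. Then
$K=K'$ by Corollary \ref{cor3.5}. Let $\mathcal X$ be the closure of the common
$\cP$-locus. Theorem \ref{thm3.4} identifies $\mathcal X$ with both $\ML$ and $\ML'$. So
every $\mu$ in $\ML$ or in $\ML'$ defines a function $I_\mu=i(-,\mu)$ on $\mathcal X$. If
$\mu$ is a multicurve, then $I_\mu(v)=v(\mu)$.

\begin{proposition}
\label{pro4.1}
There is a bijection $\alpha\mapsto\alpha'$ from the curves of $\Sigma$ to those of
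$\Sigma'$ such that $I_{\alpha'}$ is a positive multiple of $I_\alpha$. It preserves
disjointness in both directions.
\end{proposition}

\begin{proof}
Fix $v_0\in L^\infty_{\cP}(S)$. We first claim that for each $\mu\in\ML$ there is
$\mu^*\in\ML'$ with
\begin{equation}
\label{E4.1.1}\tag{E4.1.1}
I_{\mu^*}\leq I_\mu,\qquad I_{\mu^*}(v_0)=I_\mu(v_0).
\end{equation}
Suppose $\mu$ is a curve. By \eqref{E2.2.1}, $a\mu^Nb\in S'$ for all $N$. Let $\nu_N$ be
the multicurve of $\Sigma'$ in its support with the largest value at $v_0$. Then
$$I_{\nu_N}(v)\leq v(a\mu^Nb)=NI_\mu(v)+v(ab)\qquad(v\in\mathcal X),$$
with equality at $v_0$. By (M1) the sequence $\nu_N/N$ has a limit point $\mu^*$, and it
satisfies \eqref{E4.1.1}. The general case follows by approximating $\mu$ with weighted
curves and using (M1) again. The claim also holds with the two surfaces exchanged.

Now let $\mu$ be a multicurve. Applying the claim twice, we obtain $\nu\in\ML$ with
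$I_\nu\leq I_{\mu^*}\leq I_\mu$ and equality at $v_0$. Since $v_0$ is positive on curves,
Lemma \ref{lem1.3} forces $\nu=\mu$. Hence $I_{\mu^*}=I_\mu$. For a curve $\gamma$ of
$\Sigma'$, the number $i(\gamma,\mu^*)=v_\gamma(\mu)$ is an integer, because $v_\gamma$ is
integer valued on $D^\times$. So $\mu^*$ is a weighted multicurve by (M1) and (M3).

Let $\mu=\alpha$ be a curve, and let $\alpha'$ be a component of $\alpha^*$. By symmetry
$I_{\alpha'}=I_\nu$ for some $\nu\in\ML$. This function is bounded by a multiple of
$I_\alpha$, so $\nu$ is a multiple of $\alpha$ by Lemma \ref{lem1.3}. Distinct curves have
nonproportional intersection functions. Hence $\alpha'$ is unique, and by symmetry
$\alpha\mapsto\alpha'$ is bijective.

Finally let $\alpha,\beta$ be disjoint and let $\mu=\alpha\beta$. Then
$I_{\mu^*}=rI_{\alpha'}+r'I_{\beta'}$ with $r,r'>0$. Evaluating at $\mu^*$ gives
$i(\mu^*,\alpha')=0$. Evaluating at $\alpha'$ then gives $i(\alpha',\beta')=0$.
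\end{proof}

\begin{proof}[Proof of Theorem \ref{thm0.4}]
The implications (1) $\Rightarrow$ (2) $\Rightarrow$ (3) are clear.

(3) $\Rightarrow$ (4). By Lemma \ref{lem2.2} we are in the above situation, and
$\Sigma\cong\Sigma'$ by Corollary \ref{cor3.5}. Fix $v$ in the common locus. Its value
group is generated by the values of curves. So by Lemma \ref{lem3.2}(1,2), the values of
$\langle-,-\rangle$ generate the same group as $q^e$, and also the same group as $(q')^e$.
If $q$ is not a root of unity, this proves (4).

Otherwise both surfaces are closed. By Proposition \ref{pro4.1} and Theorem \ref{thm1.5}
we can identify them so that $\alpha'=\alpha$ as curves. The resulting map
$\Phi:\ML\to\mathcal X\to\ML'$ satisfies
$$i(\Phi\lambda,\alpha)=r_\alpha\, i(\lambda,\alpha)$$
with $r_\alpha>0$. By Lemma \ref{lem1.3}, $\Phi$ multiplies each curve $\beta$ by a scalar,
and this scalar equals $r_\alpha$ for every $\alpha$ that meets $\beta$. Any two curves
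meet a common third curve, so $r_\alpha=r$ is constant. For a nonseparating $\beta$, the
value group of $v_\beta$ is $\Z$ when computed in $S$ and $r\Z$ when computed in $S'$.
Hence $r=1$, that is, $v(\alpha)=v(\alpha')$ for all curves. Take $\alpha,\beta$ meeting
once. By Lemma \ref{lem3.2}(2),
$$q^{\pm2}=\langle\alpha,\beta\rangle=\langle\alpha',\beta'\rangle=(q')^{\pm2}.$$

(4) $\Rightarrow$ (1). An orientation-reversing homeomorphism gives
$S_q(\Sigma)\cong S_{q^{-1}}(\Sigma)$, and a spin structure gives
$S_q(\Sigma)\cong S_{-q}(\Sigma)$ \cite{Ba}. It remains to show that
$S_q(\Sigma)\cong S_{\zeta q}(\Sigma)$ when $g=0$ and $\zeta^2=-1$.

Let $|\mu|$ be the number of components of a crossingless diagram, peripheral and trivial
ones included. Let $\mu,\nu$ be crossingless diagrams without trivial loops. Consider a
smoothing $\xi$ of the diagram $\mu\nu$ that carries the factor $q^j$. The number
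$\zeta^j(-1)^{|\xi|}$ is independent of $\xi$, since in genus zero changing one crossing
changes $j$ by $\pm2$ and $|\xi|$ by $\pm1$. After filling in the punctures, $\mu\nu$ is an
unlink with bracket $(-q^2-q^{-2})^{|\mu|+|\nu|}$. Substituting $\zeta q$ for the variable
$q$ shows that the above number is $(-1)^{|\mu|+|\nu|}$. This says that
$\mu\mapsto(-1)^{|\mu|}\mu$ is the required isomorphism.
\end{proof}

\section{Proofs of Theorems \ref{thm0.2} and \ref{thm0.3}}

Let $\phi:S\to S'$ be an isomorphism, where both pairs are admissible. Identifying $D$ with
$D'$ through $\phi$, we obtain the bijection $\alpha\mapsto\alpha'$ of Proposition
\ref{pro4.1}.

\begin{lemma}
\label{lem5.1}
$\phi(\alpha)=\pm\alpha'$ for every curve $\alpha$.
\end{lemma}

\begin{proof}
Each $\nu\in\supp\phi(\alpha)$ satisfies $I_\nu\leq I_\alpha$, so it is a power of $\alpha'$
by Lemma \ref{lem1.3}. Thus $\phi(\alpha)\in K'[\alpha']$. By symmetry
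$\phi(\alpha)=a\alpha'+b$ with $a,b\in K'$ and $a\neq0$.

Take $d$ and $k$ for $\alpha$ as in Lemma \ref{lem1.6}(3). Put $s=s_k$ and $u=(q')^r$, where
$r=v_{\alpha'}(\phi(d))$, and put $s'=u^2+u^{-2}$. Apply Lemma \ref{lem1.6}(1) in $S'_{K'}$
to the element $\phi(d)$ and the polynomial $F_k(ax+b,ay+b)$. We get
\begin{multline*}
a^2(s'-s)(T^2+T^{-2})+ab(2-s)(u+u^{-1})(T+T^{-1})\\
+a^2(4-ss')+(2-s)b^2+s^2-4=0.
\end{multline*}
Hence $s'=s$. Since $s\neq\pm2$ and $(u+u^{-1})^2=s+2$, it follows that $b=0$ and $a^2=1$.
\end{proof}

\begin{lemma}
\label{lem5.2}
The bijection $\alpha\mapsto\alpha'$ is induced by a homeomorphism.
\end{lemma}

\begin{proof}
By Corollary \ref{cor3.5} and Theorem \ref{thm1.5}, only $(g,m)=(1,2)$ needs attention. By
symmetry it suffices to rule out a separating curve $\delta$ with $\delta'$ nonseparating.
Choose neighbors $\alpha,\beta$ in the torus block bounded by $\delta$. Then $\alpha',\beta'$
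lie in the sphere block obtained by cutting along $\delta'$.

By Theorem \ref{thm3.4} and Lemma \ref{lem5.1}, the function
$\gamma\mapsto i(\alpha',\gamma')$ is the intersection function of a lamination on $\Sigma$.
By Lemma \ref{lem1.3} this lamination is a multiple of $\alpha$. So $\beta'$ has the least
positive intersection with $\alpha'$ among the curves disjoint from $\delta'$, which means
that $\alpha',\beta'$ are neighbors. By \eqref{E1.2.1} the support of $\alpha'\beta'$ consists
of two curves different from $\delta'$ and at least one power of $\delta'$. But
$\phi(\alpha\beta)$ is a combination of two curves, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm0.3}]
A homeomorphism induces an isomorphism of skein algebras, which inverts the parameter if it
reverses orientation. So by Lemmas \ref{lem5.1} and \ref{lem5.2} we may assume that
$\Sigma'=\Sigma$ and $\phi(\alpha)=\pm\alpha$ for all curves. It remains to treat the
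peripheral loops.

Recall that $\phi(K)=K$. Apply $\phi$ to \eqref{E1.2.1} in a sphere block and compare with
the same relation in $S'$. This gives $\phi(c_\gamma)=\pm c_\gamma$. A pants decomposition has
at least two pairs of pants, so each $p_j$ is a boundary component of a sphere block. Another
boundary component $b_2$ of this block is a curve, and for a suitable $\gamma$,
$$c_\gamma=p_jb_2+b_3b_4.$$
If $b_3b_4\notin Kb_2$, comparing coefficients of $b_2$ gives $\phi(p_j)=\pm p_j$.

Otherwise the block has boundary $p_1,p_2,b,b$, so $(g,m)=(1,2)$. Then $\phi$ preserves
$(p_1+p_2)b$ and $p_1p_2+b^2$ up to sign. Thus $\phi(p_1+p_2)=\pm(p_1+p_2)$ and
$\phi(p_1p_2)=p_1p_2$, and $\phi$ fixes or exchanges $p_1,p_2$ up to sign. If it exchanges
them, we compose with the hyperelliptic involution, which exchanges the punctures and fixes
every curve.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm0.2}]
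Let $\phi\in\Aut S$, and let $h$ be given by Theorem \ref{thm0.3}. If $h$ reversed
orientation, \eqref{E1.2.1} would give $Q=\pm Q^{-1}$, contrary to $q^8\neq1$. Composing with
$h^{-1}$, we may assume that $\phi(\gamma)=\epsilon(\gamma)\gamma$ with
$\epsilon(\gamma)=\pm1$ for all simple loops, where $\epsilon=1$ on contractible ones. Extend
$\epsilon$ multiplicatively to closed embedded $1$-manifolds.

We claim that $\epsilon$ depends only on the class in $H_1(\Sigma,\Z/2)$. Homologous
$1$-manifolds cobound an embedded surface in $\Sigma\times[0,1]$. So they are related by
isotopies, by births and deaths of trivial loops, and by saddles. A saddle exchanges the two
smoothings of a figure-eight graph, whose regular neighborhood is a one-holed torus or a pair
of pants.

In the first case the two smoothings are $\gamma$ and $\bar\gamma$ in \eqref{E1.2.1}, and both
have the sign $\epsilon(\alpha)\epsilon(\beta)$. In the second case we need the signs of the
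three boundary loops to have product $1$. If one of the loops is contractible, the other two
are isotopic and this is clear. If not, the pants lies in a sphere block, with boundary
$\gamma,b_1,b_2$. Then \eqref{E1.2.1} gives
$$\epsilon(\gamma)=\epsilon(\alpha)\epsilon(\beta)=\epsilon(b_1)\epsilon(b_2).$$
This proves the claim.

A product $\mu\nu$ is a nonzero combination of diagrams in the class $[\mu]+[\nu]$. So
$\epsilon$ is a character of $H_1(\Sigma,\Z/2)$, and the map in the theorem is surjective. An
element of its kernel is a mapping class that fixes every curve and every puncture. For
$n\geq2$ the only nontrivial such class is the hyperelliptic involution of the closed surface
of genus two \cite[Section 3.4]{FM}.
\end{proof}

\section{Comments, questions and examples}

\begin{remark}
Suppose $\Sigma$ is closed and $q$ is a root of unity. A valuation of $D$ is then determined by
its restriction to the center, and those in $L^\infty_{\cP}(S)$ are totally ramified over the
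center \cite{TW}. So in this case our locus is a set of points at infinity of the center,
singled out by ramification. This is the closest contact with the discriminant sets of
\cite{LWZ}.
\end{remark}

\begin{example}
Let $\Sigma$ be closed of genus at least two, and let $q$ be a primitive fifth root of unity.
The algebras $S_q(\Sigma)$ and $S_{q^2}(\Sigma)$ are conjugate under an automorphism of $\C$.
They have isomorphic centers \cite{FKL1} and the same PI-degree. By Theorem \ref{thm0.4} they
are not derived equivalent over $\C$.
\end{example}

Some restriction on $q$ is necessary.

\begin{example}
The surfaces with $(g,m)=(0,5)$, $(1,3)$ and $(2,1)$ all have a free fundamental group of rank
four. Their skein algebras at $q=-1$ are therefore isomorphic, so Theorems \ref{thm0.3} and
\ref{thm0.4} fail there.
\end{example}

Our arguments do not cover eighth roots of unity. For punctured surfaces at the other roots of
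unity they give a partial answer. Apart from the condition $q^8\neq1$, admissibility entered
the proof of Theorem \ref{thm0.2} only through the equality $\phi(K)=K$. Hence, whenever
$n\geq2$ and $q^8\neq1$, that theorem describes the group of all automorphisms that map
$\C[p_1,\dots,p_m]$ onto itself.

\begin{question}
Let $q$ be a root of unity with $q^8\neq1$. Does every automorphism of $S_q(\Sigma)$ preserve
$\C[p_1,\dots,p_m]$?
\end{question}

\begin{question}
Let $\Sigma$ be closed of genus at least two. Is every Morita self-equivalence of $S_q(\Sigma)$
induced by an automorphism when $q$ is not a root of unity?
\end{question}

\end{document}
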